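\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\def\<{\langle}\def\>{\rangle}
\def\m{\mathbf m}\def\s{\mathbf s}\def\u{\mathbf u}\def\bj{\mathbf j}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cD{\mathcal D}
\def\cE{\mathcal E}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cN{\mathcal N}
\def\cO{\mathcal O}\def\cS{\mathscr S}\def\cT{\mathcal T}\def\cU{\mathcal U}
\def\cV{\mathcal V}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\def\fp{\mathfrak p}\def\fb{\mathfrak b}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

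\begin{document}
\title{Eyring--Kramers law for Lindblad equations with detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a quantum particle in a multi-well Morse potential, driven to its Gibbs state by a Lindblad equation with KMS detailed balance, with or without the Hamiltonian term. We compute all the exponentially small eigenvalues, prefactor included, in the semiclassical limit at a temperature proportional to Planck's constant. They obey an Eyring--Kramers law containing the quantum corrections of Wigner, Wolynes and Affleck. For the Gaussian quantum Gibbs samplers, the law holds above twice the crossover temperature, and we show that this threshold is optimal.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivations}

A classical particle in a potential $V$, coupled to a bath at low temperature $T$, leaves the well of a minimum $\m$ through a saddle point $\s$ at the rate
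\begin{equation}\label{classical}
\frac{\mu}{2\pi}\Big(\frac{\det\Hess V(\m)}{|\det\Hess V(\s)|}\Big)^{1/2}e^{-(V(\s)-V(\m))/T},
\end{equation}
where $\mu$ is the growth rate of the unstable mode of the damped motion at $\s$. This is the Eyring--Kramers law \cite{Kr}. It is now a theorem on the small eigenvalues of the generator, for reversible diffusions \cite{BEGK,BGK,HKN}, for the Kramers--Fokker--Planck operator \cite{HHS}, and for non-reversible processes with a Gibbs measure \cite{LM,BLM}.

The quantum version of the question is almost as old. Let $h$ be Planck's constant, and let $\varpi^2$ and $-\omega^2$ be the curvatures of a one-dimensional potential at $\m$ and $\s$. Above the crossover temperature $h\omega/2\pi$, the works of Wigner \cite{Wi}, Wolynes \cite{Wo} and Affleck \cite{Af} predict, when friction is neglected, the rate
\begin{equation}\label{wigner}
\frac{\omega}{2\pi}\,\frac{\sinh(h\varpi/2T)}{\sin(h\omega/2T)}\,e^{-(V(\s)-V(\m))/T}.
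\end{equation}
We refer to \cite{HTB} for a review. The usual derivations continue the free energy analytically, or compute a stationary flux across a parabolic barrier \cite{AGI}. They do not locate the spectrum of a dissipative dynamics.

A natural dynamics for this purpose has recently appeared. Chen, Kastoryano and Gily\'en \cite{CKG}, and then Ding, Li and Lin \cite{DLL}, constructed Lindblad generators which preserve the Gibbs state exactly without resolving the individual energy levels. They are known as quantum Gibbs samplers and satisfy the Kubo--Martin--Schwinger (KMS) detailed balance condition. Equations with this symmetry also arise from a weak coupling to a bath \cite{SA}. Becker, Rouz\'e and Salzmann \cite{BRS} constructed the semigroups in infinite dimension, in particular for Schr\"odinger operators.

What is known about the metastability of these generators consists mainly of lower bounds on mixing times, obtained by bottleneck arguments \cite{GKZ,RPBK,Hu}. The paper \cite{Hu} also contains a formal description of the barrier crossing in a mean field model. The correspondence between Lindblad and Fokker--Planck evolutions \cite{GHZ} does not reach exponentially long times. The closest sharp result is due to Becker and Zworski \cite{BZ}, in dimension one, for the Lindbladian whose jump operator is the Witten differential. There, the stationary state is pure and the diagonal of the density matrix solves a closed classical equation, so that the rate is a classical one. To our knowledge, no Eyring--Kramers law has been proved for a KMS generator associated with a multi-well Schr\"odinger operator. We prove such a law here, in the regime where $h/T$ is fixed and the quantum corrections in \eqref{wigner} are of order one.

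\subsection{Framework and results}

Fix $b>0$. For small $h>0$, consider on $L^2(\R^d)$
\[
H=-\frac{h^2}{2}\Delta+V,\qquad \rho=e^{-bH/h},
\]
so that the temperature is $h/b$. Throughout, $V$ is smooth and satisfies
\begin{gather}
\partial^\alpha V=\cO(1)\ \text{ for }|\alpha|\ge2,\qquad x\cdot\nabla V(x)\ge |x|^2/C-C,\tag{Confin}\label{Confin}\\
\text{the critical points of $V$ are non-degenerate},\tag{Morse}\label{Morse}\\
\Hess V\ge-\omega_0^2\ \text{ on }\R^d,\ \text{ for some }0<\omega_0<2\pi/b.\tag{Cross}\label{Cross}
\end{gather}
If the curvature of $V$ is most negative at a saddle point, \eqref{Cross} says exactly that the temperature is above the crossover temperature of that point.

Let $\cT_tA=e^{itH/h}Ae^{-itH/h}$, and let $\cA=\frac ih[H,\cdot\,]$ be the generator of this group. Given a Gaussian filter $f(t)=(2\pi\tau^2)^{-1/2}e^{-t^2/2\tau^2}$, $\tau>0$, we set
\[
L_j(z)=\int_\R f(r-z)\,\cT_r(x_j)\,dr,\qquad z\in\C,\quad 1\le j\le d .
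\]
For $\kappa\in\R$ and $\gamma>0$, the generator of interest acts on observables by
\begin{equation}\label{lindblad}
\cL A=\kappa\,\frac ih[H,A]+\frac\gamma h\sum_{j=1}^d\Big(i[C_j,A]+J_j^*AJ_j-\frac12\{J_j^*J_j,A\}\Big),\qquad J_j=L_j(ib/4).
\end{equation}
The matrix element of $C_j$ between energies $E$ and $E'$ is that of $J_j^*J_j$, multiplied by $\frac i2\tanh\frac{b(E-E')}{4h}$. For $\kappa=0$, this is the Gaussian sampler of \cite{DLL,BRS}. For $\kappa=1$, it is a quantum Kramers equation.

As in \cite{BRS}, we work in the space $\cH$ of Hilbert--Schmidt operators, through the map $A\mapsto\rho^{1/4}A\rho^{1/4}$. Put
\begin{gather}
B_{j,t}Y=h^{-1/2}\big(L_j(t+ib/4)Y-YL_j(t-ib/4)\big),\nonumber\\
\cE(Y,Z)=\sum_{j}\int_\R g(t)\<B_{j,t}Y,B_{j,t}Z\>\,dt,\qquad \fp(Y,Z)=\cE(Y,Z)-\kappa\<\cA Y,Z\>.\label{form}
\end{gather}
It is known (see \cite{Pa} and \cite[Section X]{CR}) that the above map turns $-\cL$ into the operator with form $\fp$ and weight
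\begin{equation}\label{sech}
g(t)=\frac{\gamma}{b\cosh(2\pi t/b)} .
\end{equation}
The Gaussian sampler of \cite{CKG} corresponds to the convolution of \eqref{sech} with a Gaussian. We take \eqref{form} as the definition, and we allow any even integrable weight $g\ge0$ which is bounded below by a positive constant near $0$. We show in Section \ref{s2} that, for small $h$, $\fp$ is a closed sectorial form on
\[
\cB^1=\{Y\in\cH;\ x_jY,\ Yx_j,\ \partial_jY,\ Y\partial_j\in\cH\text{ for all }j\}.
\]
The associated operator $P$ has compact resolvent, and $P\rho^{1/2}=P^*\rho^{1/2}=0$. Its eigenvalues are the relaxation rates of the equation.

Let $\cU$ be the finite set of critical points of $V$. Near a critical point $\s$ of index one, the set $\{V<V(\s)\}$ has two connected components, which we call the sides of $\s$. Following \cite{HHS}, $\s$ is separating if its sides lie in different components of $\{V<V(\s)\}$. We then choose a local minimum $\m_\s^\pm$ in each of these two components, and we write $-\omega_\s^2$ for the negative eigenvalue of $\Hess V(\s)$. The set of separating saddle points is denoted by $\cV$. Our last assumption is
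\begin{equation}\tag{Weight}\label{Weight}
\int_\R g(t)e^{2\omega_*|t|}dt<\infty\quad\text{for some }\omega_*>\max_{\s\in\cV}\omega_\s .
\end{equation}
For the samplers of \cite{CKG,DLL}, it means that $b\omega_\s<\pi$ for all $\s\in\cV$.

Denoting by $\varpi_j^2$ the positive eigenvalues of the Hessian at the point under consideration, we attach to a minimum $\m$ and to $\s\in\cV$ the partition functions
\[
\cZ_\m=\frac{e^{-bV(\m)/h}}{\prod_{j=1}^d2\sinh(b\varpi_j/2)},\qquad
\cZ_\s=\frac{e^{-bV(\s)/h}}{2\sin(b\omega_\s/2)\prod_{j=2}^d2\sinh(b\varpi_j/2)} .
\]
With $\widehat g(\omega)=\int g(t)\cosh(2\omega t)\,dt$, we also define
\begin{equation}\label{mu}
\mu_\s=\sqrt{\kappa^2\omega_\s^2+\eta_\s^2\,\widehat g(\omega_\s)^2}-\eta_\s\,\widehat g(0)>0,\qquad \eta_\s=e^{\tau^2\omega_\s^2}\,\frac{\sin(b\omega_\s/2)}{\omega_\s}.
\end{equation}
These numbers define a reversible Markov chain on the set of the $n_0$ local minima, through the forms
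\[
\cD(u)=\sum_{\s\in\cV}\frac{\mu_\s}{2\pi}\,\cZ_\s\,|u(\m_\s^+)-u(\m_\s^-)|^2,\qquad \cN(u)=\sum_\m\cZ_\m|u(\m)|^2 .
\]
Let $0=\Lambda_1<\Lambda_2\le\dots\le\Lambda_{n_0}$ be the eigenvalues of $\cD$ with respect to $\cN$.

\begin{theorem}\label{main}
Assume \eqref{Confin}, \eqref{Morse}, \eqref{Cross} and \eqref{Weight}, and let $\kappa\in\R$. There is $\varepsilon_*>0$ such that, for $h$ small enough, $P$ has exactly $n_0$ eigenvalues in $\{\Re z\le\varepsilon_*\}$, counted with algebraic multiplicity. They can be numbered so that $\lambda_1=0$ and
\[
\lambda_k=(1+o(1))\,\Lambda_k\quad\text{as }h\to0,\qquad 2\le k\le n_0 .
\]
\end{theorem}

No genericity is required, so that symmetric wells are allowed. To obtain closed formulas, we use the labeling of \cite{HKN,HHS} in the following form. Order the minima so that $V(\m_1)\le\dots\le V(\m_{n_0})$, and put $E_1=\R^d$. For $k\ge2$, let $\sigma_k>V(\m_k)$ be the largest level such that the component $E_k$ of $\{V<\sigma_k\}$ containing $\m_k$ contains no $\m_l$ with $l<k$. Let $\bj(k)$ be the non-empty set of the $\s\in\cV$ with $V(\s)=\sigma_k$ and one side in $E_k$.

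\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main}, the following holds.

$i)$ If $n_0=2$, then $\displaystyle\lambda_2=(1+o(1))\sum_{\s\in\cV}\frac{\mu_\s}{2\pi}\Big(\frac{\cZ_\s}{\cZ_{\m_1}}+\frac{\cZ_\s}{\cZ_{\m_2}}\Big)$.

$ii)$ If each $\m_k$ is the only global minimum of $V$ in $E_k$ and the sets $\bj(k)$ are disjoint, then the non-zero small eigenvalues of $P$ are, up to their order,
\begin{equation}\label{EK}
(1+o(1))\sum_{\s\in\bj(k)}\frac{\mu_\s}{2\pi}\,\frac{\cZ_\s}{\cZ_{\m_k}},\qquad 2\le k\le n_0 .
\end{equation}
\end{corollary}

For the generator \eqref{lindblad}, we have $\widehat g(\omega)=\gamma/(2\cos(b\omega/2))$, and therefore
\[
\mu_\s=\sqrt{\kappa^2\omega_\s^2+\frac{\gamma^2\eta_\s^2}{4\cos^2(b\omega_\s/2)}}-\frac{\gamma\eta_\s}{2}.
\]
Take $\kappa=1$. Letting $\gamma\to0$ in \eqref{EK} gives \eqref{wigner}. Letting $b,\tau\to0$ with $\gamma b=2\gamma_0$ gives \eqref{classical}, with Kramers' value $\mu=(\omega_\s^2+\gamma_0^2/4)^{1/2}-\gamma_0/2$. On the other hand, $\mu_\s$ blows up when $b\omega_\s\to\pi$, that is, at twice the crossover temperature. The next result shows that the law does break down there.

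\begin{theorem}\label{sharp}
Assume \eqref{Confin}, \eqref{Morse} and \eqref{Cross}. Let $\kappa=0$, $n_0=2$, and let $g$ be given by \eqref{sech}. If $b\omega_\s\ge\pi$ for some $\s\in\cV$, then the second eigenvalue of $P$ satisfies
\[
\lim_{h\to0}\ \lambda_2\,e^{b(\sigma_2-V(\m_2))/h}=+\infty .
\]
\end{theorem}

We do not determine the rate of this divergence, and we say nothing about temperatures below the crossover.

Let us comment on the proof. Our quasimodes are the products of the kernel of $\rho^{1/2}$ with error functions, whose phase turns the saddle point into a non-degenerate minimum. Such cut-offs go back to \cite{BEGK}, and their use for non-self-adjoint spectral problems is due to \cite{LM,BLM}. The new difficulty is that the $L_j$ are non-local. Pseudodifferential calculus describes them up to $\cO(h^\infty)$ at best, whereas the quantities to be computed are exponentially small. We overcome this with an exact identity (Lemma \ref{flux}), which expresses $B_{j,t}Y$ in terms of fluxes such as $\cA Y$. After normalization, these fluxes are wave packets at the saddle points, and the harmonic approximation applies to them. The Hamiltonian term is then compensated by translating each flux in time.

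Section \ref{s2} contains the estimates on the propagator and on the heat kernel, and a rough localization of the spectrum. The flux identity and the model problem at a saddle point are treated in Section \ref{s3}. The quasimodes are assembled in Section \ref{s4}, and the results above are proved in Section \ref{s5}.

\section{Preliminary results}\label{s2}

\subsection{The quadratic models}

We identify $\cH$ with $L^2(\R^{2d})$, and we write the variables of a kernel as $X=(x+x')/2$ and $v=x-x'$. Since $\cA=-ih\nabla_X\cdot\nabla_v+\frac ih(V(x)-V(x'))$, every smooth function $\chi(X)$ satisfies
\begin{equation}\label{comm}
\cA(\chi Z)-\chi\,\cA Z=-ih\nabla\chi\cdot\nabla_vZ .
\end{equation}
Let $\|Z\|_n=\sum_{|\alpha|+|\alpha'|\le n}\|(x,x')^\alpha\partial^{\alpha'} Z\|$, so that $\|\cdot\|_1$ is the norm of $\cB^1$. By \eqref{Confin}, $\cB^1$ is the form domain of $Z\mapsto HZ+ZH$, and the Schwartz space $\cS$ is the space of its smooth vectors. Hence $\cT_t$ preserves both spaces, with bounded orbits for fixed $h$. Since
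\begin{equation}\label{cov}
B_{j,t}=\cT_tB_{j,0}\cT_{-t},
\end{equation}
the forms $\cE$ and $\<\cA\cdot,\cdot\>$ are bounded on $\cB^1$. The second one is purely imaginary on the diagonal. We write $\cE(Z)=\cE(Z,Z)$ and $\|Z\|_\cE^2=\cE(Z)+\|Z\|^2$, and we denote by $K$ the kernel of $\rho^{1/2}$.

For $\u\in\cU$, define a unitary map by $(U_\u Z)(x,x')=h^{-d/2}Z\big(\frac{x-\u}{\sqrt h},\frac{x'-\u}{\sqrt h}\big)$, and set
\[
H^h=\frac{p^2}2+V_h,\qquad p=-i\nabla,\qquad V_h(x)=\frac{V(\u+\sqrt hx)-V(\u)}h,\qquad V_0(x)=\frac12x\cdot\Hess V(\u)x .
\]
A superscript $h\in[0,1]$ indicates an object built from $H^h$, with Planck's constant equal to one. Thus
\[
U_\u^*\cT_tU_\u=\cT_t^h,\qquad U_\u^*B_{j,t}U_\u=B_{j,t}^h,\qquad U_\u^*K=e^{-bV(\u)/2h}K^h .
\]

The family $(B_{j,t})_j$ transforms as a vector under rotations. When working at $\u$, we may therefore assume that $\Hess V(\u)=\operatorname{diag}(-\omega_j^2)$, with $\omega_j\in(0,\omega_0]\cup i(0,\infty)$. Put $\vartheta_j=b\omega_j/4$ and $Q_j=e^{\tau^2\omega_j^2/2}$. By \eqref{Cross}, the real $\vartheta_j$ belong to $(0,\pi/2)$. The flow $\cT^0_z(x_j)$ is the entire function
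\[
x_j(z)=x_j\cosh\omega_jz+p_j\,\frac{\sinh\omega_jz}{\omega_j},
\]
and $L^0_j(z)=Q_jx_j(z)$. A direct computation gives
\begin{equation}\label{B0}
Q_j^{-1}B^0_{j,t}=\cosh(\omega_jt)\Big(\cos\vartheta_j\,v_j+\frac{2\sin\vartheta_j}{\omega_j}\partial_{v_j}\Big)-i\,\frac{\sinh(\omega_jt)}{\omega_j}\Big(\cos\vartheta_j\,\partial_{X_j}-2\omega_j\sin\vartheta_j\,X_j\Big).
\end{equation}
The distributions annihilated by the two brackets, for all $j$, are the multiples of Mehler's kernel
\begin{equation}\label{mehler}
K^0=\prod_j\Big(\frac{\omega_j}{2\pi\sin2\vartheta_j}\Big)^{1/2}\exp\Big(\omega_j\tan\vartheta_j\,X_j^2-\frac{\omega_j}4\cot\vartheta_j\,v_j^2\Big).
\end{equation}
It belongs to $\cH$ if and only if $\u$ is a minimum, and then $\|K^0\|^2=e^{bV(\u)/h}\cZ_\u$.

The convergence statement below is a form of Hepp's wave packet approximation \cite{He}. We also need the sharp growth rate, for all times.

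\begin{lemma}\label{prop}
Let $\u\in\cU$ and $\omega_*>0$ satisfy $\Hess V(\u)>-\omega_*^2$. Uniformly in $h\in[0,1]$ and $t\in\R$,
\begin{equation}\label{growth}
\|\cT^h_tZ\|_1+\|B^h_{j,t}Z\|+\|(B^h_{j,t})^*Z\|\le Ce^{\omega_*|t|}\|Z\|_2 .
\end{equation}
If $Z^h\to Z^0$ in $\cS$ as $h\to0$, then, for each $t$, $\cT_t^hZ^h\to\cT^0_tZ^0$ in $\cB^1$, while $B^h_{j,t}Z^h\to B^0_{j,t}Z^0$ and $(B^h_{j,t})^*Z^h\to(B^0_{j,t})^*Z^0$ in $\cH$.
\end{lemma}

\begin{proof}
For $h=0$, the first bound follows from the explicit linear flow. Let $h>0$. Choose $\delta>0$ such that $V_h(x)\ge-\omega_*^2|x|^2/2$ for $|x|\le R:=\delta/\sqrt h$. Let $\varphi_1$ be smooth, concave and non-decreasing on $[0,\infty)$, equal to the identity near $0$ and constant on $[1,\infty)$. Set $\varphi(x)=R\varphi_1(|x|/R)$ and $\psi=|\nabla\varphi|$. Concavity gives $\psi|x|\le\varphi$, hence $-2\psi^2V_h\le\omega_*^2\varphi^2$.

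Let $Z_t=e^{itH^h}Z$ and $N(t)=\|\varphi Z_t\|$. The norm $\|H^hZ_t\|$ is constant and bounded by $C\|Z\|_2$. Integrating by parts, we get
\[
\|\psi\,pZ_t\|^2=2\Re\<H^hZ_t,\psi^2Z_t\>-2\<\psi^2V_hZ_t,Z_t\>+\tfrac12\<\Delta(\psi^2)Z_t,Z_t\>\le C\|Z\|_2^2+\omega_*^2N(t)^2 .
\]
Moreover $|(N^2)'|\le2N\|\psi\,pZ_t\|$. Thus $N(t)\le Ce^{\omega_*|t|}\|Z\|_2$ by Gronwall's lemma. Next, \eqref{Confin} implies $V_h\ge c|x|^2-C\varphi^2$, so that
\[
\tfrac12\|pZ_t\|^2+c\|xZ_t\|^2\le\<H^hZ,Z\>+CN(t)^2 .
\]
These norms are unchanged when $Z_t$ is multiplied on the right by $e^{-itH^h}$. Arguing in the same way on the right, we obtain the bound on $\cT_t^hZ$.

By Duhamel's formula, for $Z\in\cS$,
\[
\cT^h_tZ-\cT^0_tZ=\int_0^t\cT^h_{t-r}\big(i[V_h-V_0,\cT^0_rZ]\big)dr .
\]
The commutator is $\cO(\sqrt h)$ for $\|\cdot\|_2$, which gives the convergence in $\cB^1$. In particular, $\cT^h_t\to\cT^0_t$ strongly on $\cH$. The statements on $B^h_{j,t}$ and its adjoint follow from $\cT^h_r(x_j)Z=\cT^h_r(x_j\cT^h_{-r}Z)$, its analogue on the right, and the Gaussian decay of $f$ on horizontal lines.
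\end{proof}

\subsection{The heat kernel and the effective potential}

For $0<a\le b/2$, let $S_a(q)=\int_0^a(\frac12|\dot q|^2+V(q))$ be the Euclidean action, and set
\[
w_a(X)=a^{-1}\min\{S_a(q);\ q(0)+q(a)=2X\},\qquad w=w_{b/2}.
\]
Let $D(x,x')$ be the minimum of $S_{b/2}$ over the paths from $x$ to $x'$.

\begin{lemma}\label{eff}
$i)$ The function $w$ is smooth, and $|X|^2/C-C\le w\le V$. It has the same critical points and critical values as $V$. At $\u\in\cU$,
\[
b\,w(\u+X)=bV(\u)-2\sum_j\omega_j\tan\vartheta_j\,X_j^2+\cO(|X|^3),
\]
so that $\u$ is non-degenerate for $w$ and has the same index for $w$ and $V$.

$ii)$ One has $D(x,x')\ge\frac b2w(X)+c|v-v(X)|^2$, where $|v(X)|\le C|\nabla V(X)|$.

$iii)$ For every $\sigma$, the inclusion $\{V<\sigma\}\subset\{w<\sigma\}$ induces a bijection between connected components.
\end{lemma}

\begin{proof}
Every path is uniquely written $q=X+y$, with $X$ constant and $y(0)+y(a)=0$. By Fourier expansion, such a $y$ satisfies $\int|\dot y|^2\ge(\pi/a)^2\int|y|^2$. Since $a\omega_0<\pi$, the functional $y\mapsto S_a(X+y)$ is uniformly convex on $H^1$. Its minimizer $y_X$ depends smoothly on $X$ and $a$, and $\|y_X\|_{H^1}\le C|\nabla V(X)|$. This gives $ii)$, with $v(X)=y_X(0)-y_X(b/2)$. The same Poincar\'e inequality yields
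\[
|X|^2/C-C\le w_a\le V\qquad\text{and}\qquad V-w_a\le Ca^2|\nabla V|^2,
\]
uniformly in $a$. Setting $w_0=V$, we see that $w_a(X)$ is continuous on $[0,b/2]\times\R^d$.

If $X$ is critical for $w_a$, then $q=X+y_X$ is critical for $S_a$ with free endpoints. Hence $\ddot q=\nabla V(q)$ and $\dot q(0)=\dot q(a)=0$. Differentiating the equation and integrating against $\dot q$, we find $\int(|\ddot q|^2+\dot q\cdot\Hess V(q)\dot q)=0$. By the Poincar\'e inequality, $\dot q=0$, and so $X\in\cU$. Conversely, $y_\u=0$ for $\u\in\cU$, whence $w_a(\u)=V(\u)$ and $\nabla w_a(\u)=0$. The Hessian of $w$ at $\u$ is the one obtained for the potential $V_0$, whose minimal action is the opposite of the exponent in \eqref{mehler}. This proves $i)$.

Each component of either set in $iii)$ contains a local minimum. It is thus enough to show that two minima lying below $\sigma$ are connected in $\{V<\sigma\}$ if and only if they are connected in $\{w<\sigma\}$. Lowering $\sigma$ slightly, we can assume that it is a regular value of $V$, hence of every $w_a$. The set of $a\in[0,b/2]$ for which the two minima are connected in $\{w_a<\sigma\}$ is open. If they are not connected in $\{w_a<\sigma\}$, they are not connected in $\{w_a<\sigma+\varepsilon\}$ for some $\varepsilon>0$, and this set contains $\{w_{a'}<\sigma\}$ for $a'$ close to $a$. The set of such $a$ is therefore open too, and $iii)$ follows.
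\end{proof}

For $|\theta|\le b/4$, we introduce
\[
M_\theta[A]=e^{-(b/4+\theta)H/h}A\,e^{-(b/4-\theta)H/h}.
\]
At a given $\u\in\cU$, we write $M^h_{j,\theta}=M^h_\theta[x_j]$, $w_h(X)=h^{-1}(w(\u+\sqrt hX)-V(\u))$ and $v_h(X)=h^{-1/2}v(\u+\sqrt hX)$. Note that $|v_h(X)|\le C|X|$.

\begin{lemma}\label{heat}
Let $\mathsf e_h=\exp(-\frac b2w_h(X)-c|v-v_h(X)|^2)$. Uniformly in $h\in(0,1]$ and $\theta$,
\[
0<K^h\le C\mathsf e_h,\qquad|\partial^\alpha K^h|+|\partial^\alpha M^h_{j,\theta}|\le C_\alpha(1+|X|+|v|)^{|\alpha|+1}\mathsf e_h .
\]
As $h\to0$, $K^h\to K^0$ and $M^h_{j,\theta}\to M^0_{j,\theta}:=x_j(i\theta+ib/4)K^0$ in $C^\infty_{loc}$.
\end{lemma}

\begin{proof}
Let $a=b/2$, let $q^0$ be the segment from $x$ to $x'$, and let $\beta$ be the Brownian bridge on $[0,a]$. The Feynman--Kac formula reads
\[
K^h(x,x')=(2\pi a)^{-d/2}e^{-|v|^2/2a}\,\mathbb E\,e^{-\int_0^aV_h(q^0+\beta)} .
\]
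For $M^h_{j,\theta}$, one inserts the factor $(q^0+\beta)_j(b/4+\theta)$. Each derivative in $(x,x')$ produces factors which are $\cO(1+|x|+|x'|+\|\beta\|_\infty)$. Let $q$ be the path from $x$ to $x'$ which minimizes the action for $V_h$, and let $D_h$ be its action. By uniform convexity, $\|q\|_\infty\le C(|x|+|x'|)$. The Cameron--Martin shift $\beta\to\beta+q-q^0$ turns the exponential weight into
\[
e^{-D_h}\exp\Big(-\int_0^a\big(V_h(q+\beta)-V_h(q)-\nabla V_h(q)\cdot\beta\big)\Big)\le e^{-D_h}\exp\Big(\frac{\omega_0^2}2\int_0^a|\beta|^2\Big).
\]
Since $a\omega_0<\pi$, the last exponential belongs to $L^{1+\varepsilon}$ of the probability space for some $\varepsilon>0$. H\"older's inequality and Lemma \ref{eff} $ii)$ give the bounds.

Since $V_h\ge-\omega_0^2|x|^2/2$, dominated convergence shows that the kernels converge pointwise, hence in $C^\infty_{loc}$, to the same expectations for $V_0$. These Gaussian integrals equal $K^0$ and $q_j(b/4+\theta)K^0$, where $q$ is now the minimizer for $V_0$. Finally, $\nabla_xK^0=\dot q(0)K^0$, which gives $q_j(r)K^0=x_j(ir)K^0$.
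\end{proof}

In the original variables, the first bound yields
\begin{equation}\label{marg}
\int K^2\,dv\le Ch^{-d/2}e^{-bw(X)/h}.
\end{equation}

\subsection{Rough localization of the spectrum}

The assumption \eqref{Weight} is not used in this subsection. Choose $t_0>0$ such that $g\ge c>0$ on $[-t_0,t_0]$. For $\zeta=(x,\xi,x',\xi')\in\R^{4d}$, let $q(r)$ and $\widetilde q(r)$ be the solutions of $\ddot q=-\nabla V(q)$ with initial data $(x,\xi)$ and $(x',-\xi')$. Set
\[
\fb_{j,t}(\zeta)=(f*q_j)(t+ib/4)-(f*\widetilde q_j)(t-ib/4),\qquad\cC=\{\zeta_\u=(\u,0,\u,0);\ \u\in\cU\}.
\]

\begin{lemma}\label{symbol}
One has $N(\zeta):=\sum_j\int_{-t_0}^{t_0}|\fb_{j,t}(\zeta)|^2dt\ge c\dist(\zeta,\cC)^2$.
\end{lemma}

\begin{proof}
Let $q,\widetilde q$ be bounded continuous real functions such that $(f*q)(t+ib/4)=(f*\widetilde q)(t-ib/4)$ on an interval. The entire function $f*q$ is bounded on horizontal strips, and it is real on both $\R$ and $\R+ib/2$. By reflection, it is $ib$-periodic, hence constant. As the Fourier transform of $f$ does not vanish, $q$ and $\widetilde q$ are equal to the same constant. Trajectories being bounded, this shows that $N$ vanishes exactly on $\cC$.

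The differential of $\fb_{j,t}$ at $\zeta_\u$ is
\[
Q_j\Big(\cos\vartheta_j\,(y_j-\widetilde y_j)(t)+i\,\frac{\sin\vartheta_j}{\omega_j}\,(\dot y_j+\dot{\widetilde y}_j)(t)\Big),
\]
where $y_j$ and $\widetilde y_j$ solve $\ddot y=\omega_j^2y$. The numbers $\cos\vartheta_j$ and $\omega_j^{-1}\sin\vartheta_j$ are real and non-zero. If the differential vanishes on an interval, then $y_j=\widetilde y_j$ is constant, hence zero. Thus the zeros of $N$ are non-degenerate.

Finally, suppose that $R=|\zeta|\to\infty$ and $N(\zeta)=o(R^2)$ along a sequence. By conservation of energy and \eqref{Confin}, $q/R$ and $\widetilde q/R$ are bounded in $C^2(\R)$. A subsequence converges in $C^1_{loc}$. By the first paragraph, both limits are the same constant $e\in\R^d$, and $e\ne0$ because $|\zeta|/R=1$. Then $e\cdot\ddot q/R=-e\cdot\nabla V(q)/R\le-|e|^2/C+o(1)$ on $[0,1]$. This contradicts $\dot q/R\to0$.
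\end{proof}

\begin{proposition}\label{rough}
For small $h$, the norms $\|\cdot\|_\cE$ and $\|\cdot\|_1$ are equivalent, with constants depending on $h$. Moreover, there is $\varepsilon_0>0$ such that, for small $h$, $\cE(Z)\ge\varepsilon_0\|Z\|^2$ on a subspace of $\cB^1$ of codimension at most $n_0$.
\end{proposition}

\begin{proof}
We use the semiclassical Weyl calculus \cite{Zw}. The derivatives of order at least one of the classical flow are $\cO(e^{C|r|})$, with $C$ depending on the order. Egorov's theorem (see \cite{BR}) states that $\cT_r(x_j)=\Op(q_j(r))+\cO(h^2e^{C|r|})$ in operator norm. Consequently, on $L^2(\R^{2d})$,
\[
\sqrt h\,B_{j,t}=\Op(\fb_{j,t})+\cO(h^2),\qquad|t|\le t_0,
\]
and all the derivatives of $\fb_{j,t}$ of order at least one are bounded.

Let $e$ be a symbol which vanishes on $\cC$ and whose derivatives of order at least one are bounded. We claim that $e=\sum_j\int_{-t_0}^{t_0}c_{j,t}\fb_{j,t}\,dt$, with $c_{j,t}$ bounded together with all its derivatives. Away from $\cC$, Lemma \ref{symbol} allows us to take $c_{j,t}=e\,\overline{\fb_{j,t}}/N$. Near $\zeta_\u$, write $\fb_{j,t}=m_{j,t}(\zeta)\cdot(\zeta-\zeta_\u)$. The matrix $\sum_j\int\overline{m_{j,t}}\otimes m_{j,t}\,dt$ is invertible by the same lemma, so the components of $\zeta-\zeta_\u$, and hence $e$, have the required form. A partition of unity proves the claim. Since $\Op(c_{j,t})\Op(\fb_{j,t})=\Op(c_{j,t}\fb_{j,t})+\cO(h)$, we get
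\begin{equation}\label{ideal}
\|\Op(e)Z\|\le C\sqrt h\,\|Z\|_\cE .
\end{equation}
Let $\chi_\u$ be real cut-offs with small supports, equal to $1$ near $\zeta_\u$. Taking for $e$ the components of $(1-\sum\chi_\u)\zeta$ gives the first statement.

For the second one, we show that the bound holds when $Z$ is orthogonal to $U_\m K^0$ for all the minima $\m$. Otherwise, along a sequence $h\to0$, there are such $Z_h$ with $\|Z_h\|=1$ and $\cE(Z_h)\to0$. We apply \eqref{ideal} to $1-\sum\chi_\u$ and to the components of $\chi_\u(\zeta-\zeta_\u)$. It follows that $Z_h=\sum_\u\Op(\chi_\u)Z_h+o(1)$ and that $U_\u^*\Op(\chi_\u)Z_h$ is bounded in $\cB^1$. Along a subsequence, the latter converges in $\cH$ to some $Z_\u$, which is also the weak limit of $U_\u^*Z_h$. We may also assume that $B_{j,t}Z_h\to0$ for almost every $|t|\le t_0$. Testing against $\cS$ and using Lemma \ref{prop}, we find $B^0_{j,t}Z_\u=0$ for these $t$. By \eqref{B0}, $Z_\u$ is a multiple of $K^0$. If $\u$ is not a minimum, then $Z_\u=0$ because $K^0\notin\cH$. If it is a minimum, then $Z_\u=0$ by orthogonality. This contradicts $\|Z_h\|=1$.
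\end{proof}

In particular, $\fp$ is closed and sectorial on $\cB^1$, and $P$ has compact resolvent, as announced.

\section{Quasimodal constructions near the saddle points}\label{s3}

\subsection{The flux identity}

Let $\Psi(r,\theta)$ be a $C^1$ function from $\R\times[-b/4,b/4]$ to $\cH$, which grows at most exponentially together with its derivatives. Since $f$ is entire, an integration by parts gives
\begin{equation}\label{stokes}
\int f(r-\tfrac{ib}4)\Psi(r,-\tfrac b4)\,dr-\int f(r+\tfrac{ib}4)\Psi(r,\tfrac b4)\,dr=i\iint f(r+i\theta)(\partial_r+i\partial_\theta)\Psi\,dr\,d\theta .
\end{equation}
Given an affine function $A$ of $x$, a kernel $F\in\cS$ and a family $(R_\theta)$ in $\cS$, we set $\Gamma_F(r)=\int_0^r\cT_{r'}F\,dr'$ and
\begin{multline*}
\Phi(A,F,R)=i\iint f(r+i\theta)\,\cT_rR_\theta\,dr\,d\theta\\
-\int f(r-\tfrac{ib}4)\,(\cT_rA)\,\Gamma_F(r)\,dr+\int f(r+\tfrac{ib}4)\,\Gamma_F(r)\,(\cT_rA)\,dr .
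\end{multline*}

\begin{lemma}\label{flux}
Let $\chi$ be a smooth function on $\R^d$ such that $\nabla\chi=\sum_\s\xi_\s$, a finite sum of smooth compactly supported vector fields indexed by points $\s\in\R^d$. Set $Y=\chi(X)K$ and
\[
F_\s=-ih\,\xi_\s(X)\cdot\nabla_vK,\qquad R_{\s,j,\theta}=-ih\,\xi_\s(X)\cdot\nabla_vM_\theta[x_j-\s_j].
\]
Then
\[
\cA Y=\sum_\s F_\s\qquad\text{and}\qquad\sqrt h\,B_{j,0}Y=\sum_\s\Phi(x_j-\s_j,F_\s,R_{\s,j}).
\]
\end{lemma}

\begin{proof}
The first identity follows from \eqref{comm} and $\cA K=0$. Write $F=\cA Y$, $M_\theta=M_\theta[x_j]$ and $\Psi(r,\theta)=\cT_r(\chi M_\theta)$. We have $Y=\cT_rY-\Gamma_F(r)$, $x_jY=\chi M_{-b/4}$ and $Yx_j=\chi M_{b/4}$. Therefore
\[
\cT_r(x_j)Y=\Psi(r,-\tfrac b4)-\cT_r(x_j)\Gamma_F(r),\qquad Y\cT_r(x_j)=\Psi(r,\tfrac b4)-\Gamma_F(r)\cT_r(x_j).
\]
Since $\partial_\theta M_\theta=i\cA M_\theta$, \eqref{comm} gives $(\partial_r+i\partial_\theta)\Psi=\cT_rR_\theta$, with $R_\theta=-ih\nabla\chi\cdot\nabla_vM_\theta$. Inserting this in the definition of $B_{j,0}$ and using \eqref{stokes}, we obtain $\sqrt hB_{j,0}Y=\Phi(x_j,F,R)$.

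We now split $\nabla\chi$ by linearity. In the term associated with $\s$, replacing $x_j$ by $x_j-\s_j$ subtracts $\s_j\Phi(1,F_\s,F_\s)$. This quantity vanishes, by \eqref{stokes} applied to $\Psi=\Gamma_{F_\s}(r)$.
\end{proof}

The choice $\chi=1$, together with \eqref{cov}, shows that $B_{j,t}K=0$. Hence $PK=P^*K=0$.

\subsection{Resolution of the model problem}

Let $\s\in\cV$. We take as first coordinate axis at $\s$ the unstable direction $e_\s$, oriented towards the side associated with $\m_\s^+$. We drop the index $1$ from $\omega=\omega_\s$, $\vartheta$ and $Q$. Let $G(u)=\pi^{-1/2}\int_{-\infty}^ue^{-r^2}dr$, and define
\begin{gather*}
\chi^0=G\big(\sqrt{2\omega\tan\vartheta}\,X_1\big),\qquad Y^0=\chi^0K^0,\qquad T=(\partial_1\chi^0)K^0,\\
F^0=-i\,\partial_1\chi^0\,\partial_{v_1}K^0,\qquad R^0_{j,\theta}=-i\,\partial_1\chi^0\,\partial_{v_1}M^0_{j,\theta}.
\end{gather*}
The factor $\partial_1\chi^0$ reverses the sign of the coefficient of $X_1^2$ in \eqref{mehler}. Thus $T$, $F^0$ and $R^0_{j,\theta}$ belong to $\cS$, although $Y^0$ does not. We define $t_\s\in\R$ by
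\begin{equation}\label{ts}
\eta_\s\,\widehat g(\omega)\sinh(2\omega t_\s)=\kappa\omega,
\end{equation}
and we set
\[
n(t)=-iQ\cos\vartheta\,\frac{\sinh\omega t}\omega,\qquad I_{\s,t}=n(t-t_\s)\,\cT^0_{t_\s}T,\qquad\Gamma^0(r)=\int_0^r\cT^0_{r'}F^0dr' .
\]

\begin{lemma}\label{model}
The following identities hold.

$i)$ $B^0_{j,t}\Gamma^0(r)=\delta_{j,1}\big(n(t-r)\cT^0_rT-n(t)T\big)$ for $r\in\R$ and $t\in\C$.

$ii)$ $\Phi^0(x_j,F^0,R^0_j)=0$.

$iii)$ $\int g(t)(B^0_{1,t})^*I_{\s,t}\,dt=\kappa\,\cT^0_{t_\s}F^0$.

$iv)$ $\int g(t)\|I_{\s,t}\|^2dt=c_\s$, where $c_\s:=\frac{\mu_\s}{2\pi}e^{bV(\s)/h}\cZ_\s$ is independent of $h$.
\end{lemma}

\begin{proof}
By \eqref{comm} and \eqref{B0}, we have the pointwise identities $\cA^0Y^0=F^0$ and $B^0_{j,t}Y^0=\delta_{j,1}n(t)T$. We apply $\cA^0$ to the second one. Since $[\cA^0,B^0_{j,t}]=\partial_tB^0_{j,t}$, this gives
\[
B^0_{j,t}F^0=\delta_{j,1}\big(n(t)\cA^0T-n'(t)T\big).
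\]
Hence $B^0_{j,t}\cT_r^0F^0=\cT^0_rB^0_{j,t-r}F^0=\delta_{j,1}\partial_r\big(n(t-r)\cT^0_rT\big)$, which proves $i)$.

Commuting $\chi^0$ with $x_j(i\theta+ib/4)$, we find
\[
\chi^0M^0_{j,\theta}=x_j(i\theta+\tfrac{ib}4)Y^0+c(\theta)T,\qquad c(\theta)=-\delta_{j,1}\frac{\sin(\omega\theta+\vartheta)}{2\omega}.
\]
In particular, $c(-b/4)=0$ and $Q_jc(b/4)=-\delta_{j,1}n(ib/4)$. Applying $\cA^0+i\partial_\theta$, we get
\[
R^0_{j,\theta}=x_j(i\theta+\tfrac{ib}4)F^0+(\cA^0+i\partial_\theta)(c(\theta)T),
\]
which is an identity in $\cS$. It means that $\cT^0_rR^0_{j,\theta}=(\partial_r+i\partial_\theta)\Psi$, where
\[
\Psi(r,\theta)=x_j(r+i\theta+\tfrac{ib}4)\Gamma^0(r)+c(\theta)\cT^0_rT .
\]
We use \eqref{stokes} in the first term of $\Phi^0$. The contribution of $\theta=-b/4$ cancels the second term of $\Phi^0$. By $i)$, what remains is
\begin{align*}
\Phi^0(x_j,F^0,R_j^0)&=-\int f(r+\tfrac{ib}4)\Big(Q_j^{-1}B^0_{j,r+ib/4}\Gamma^0(r)+c(\tfrac b4)\cT_r^0T\Big)dr\\
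&=\delta_{j,1}Q^{-1}\Big(\int f(r+\tfrac{ib}4)\,n(r+\tfrac{ib}4)\,dr\Big)T .
\end{align*}
After a shift of contour, the integral vanishes because $fn$ is odd. This is $ii)$.

We have $\partial_{X_1}T=-2\omega\tan\vartheta\,X_1T$ and $F^0=-i\partial_{v_1}T=\frac{i\omega}2\cot\vartheta\,v_1T$. Taking the adjoint of \eqref{B0}, we deduce
\[
(B^0_{1,t})^*T=-4iQ\,\frac{\sin\vartheta}{\omega}\cosh(\omega t)\,F^0 .
\]
Since $\eta_\s=Q^2\sin(2\vartheta)/\omega$, \eqref{cov} then gives
\[
(B^0_{1,t})^*I_{\s,t}=-\frac{\eta_\s}\omega\sinh\big(2\omega(t-t_\s)\big)\cT^0_{t_\s}F^0 .
\]
As $g$ is even, $iii)$ follows from \eqref{ts}.

Finally, a Gaussian integration yields
\[
\|T\|^2=\frac{\omega}{2\pi\cos^2\vartheta}\prod_{j=2}^d\frac1{2\sinh(b\varpi_j/2)} ,
\]
while $\int g(t)\sinh^2(\omega(t-t_\s))\,dt=\frac12\big(\widehat g(\omega)\cosh(2\omega t_\s)-\widehat g(0)\big)=\mu_\s/2\eta_\s$ by \eqref{ts} and \eqref{mu}. This proves $iv)$.
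\end{proof}

\section{Global construction of quasimodes}\label{s4}

\subsection{A graded basis}

Let $\mathbf 1_k$ be the indicator function of the set of minima contained in $E_k$. The sets $E_k$ are nested or disjoint, and $\m_l\in E_k$ implies $l\ge k$. Thus the $\mathbf 1_k$ form a basis of the space of functions on the minima. Set $\epsilon_{k,\s}=\mathbf 1_k(\m_\s^+)-\mathbf 1_k(\m_\s^-)$. For $k\ge2$ and $V(\s)\le\sigma_k$, this number equals $\pm1$ if $\s\in\bj(k)$, and $0$ otherwise. Hence, for $k,l\ge2$,
\begin{equation}\label{Dkl}
\cD(\mathbf 1_k,\mathbf 1_l)=e^{-b(\sigma_k+\sigma_l)/2h}\Big(\sum_{\s\in\bj(k)\cap\bj(l)}\epsilon_{k,\s}\epsilon_{l,\s}c_\s+o(1)\Big).
\end{equation}

\begin{lemma}\label{graded}
Uniformly in $u=\sum\alpha_k\mathbf 1_k$ and in small $h$,
\[
\cN(u)\asymp\sum_{k\ge1}|\alpha_k|^2e^{-bV(\m_k)/h},\qquad\cD(u)\asymp\sum_{k\ge2}|\alpha_k|^2e^{-b\sigma_k/h}.
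\]
\end{lemma}

\begin{proof}
The change of variables between $(\alpha_k)$ and $(u(\m_k))$ is triangular with unit diagonal, and $V(\m_k)$ is non-decreasing. This gives the first estimate.

For the second one, we must show that the leading matrix in \eqref{Dkl} is positive definite. The argument is the one of \cite{Mi}. The matrix is block diagonal with respect to the levels $\sigma$. A null vector of a block defines a function $\sum_{\sigma_k=\sigma}\alpha_k1_{E_k}$ on the components of $\{V<\sigma\}$, which takes the same value on the two sides of each separating saddle point of level $\sigma$. This function is therefore constant in each component of $\{V\le\sigma\}$. It vanishes at the minimum of smallest index of such a component, by definition of the $E_k$. Hence it is zero.
\end{proof}

\subsection{The cut-off functions}

Fix $k\ge2$. By Lemma \ref{eff} $iii)$, the component $\Omega_k$ of $\{w<\sigma_k\}$ which contains $E_k$ contains the same minima as $E_k$. Near a point $\s$ of index one, the two half-axes in the unstable direction lie below $V(\s)$ for both $V$ and $w$. Thus $\bj(k)$ is also the set of critical points of $w$ of index one and level $\sigma_k$ which have exactly one side in $\Omega_k$.

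\begin{lemma}\label{phase}
There is $\ell\in C^\infty(\R^d)$, constant outside a compact set, such that

$i)$ $\ell(X)=\epsilon_{k,\s}\sqrt{2\omega_\s\tan(b\omega_\s/4)}\;e_\s\cdot(X-\s)$ near each $\s\in\bj(k)$,

$ii)$ $\ell>0$ on $\Omega_k$, and $\ell<0$ on $\{w<\sigma_k\}\setminus\Omega_k$,

$iii)$ $bw+2\ell^2>b\sigma_k$ outside $\bj(k)$, and each $\s\in\bj(k)$ is a non-degenerate minimum of $bw+2\ell^2$.
\end{lemma}

\begin{proof}
Let $\Sigma=\{w\le\sigma_k\}$. By the Morse lemma, each point of $\Sigma\setminus\bj(k)$ has a neighborhood in $\Sigma$ which is either contained in $\overline{\Omega_k}$ or disjoint from it. We look for $\ell$ such that
\begin{equation}\label{convex}
\pm\ell>\big(b(\sigma_k-w)/2\big)^{1/2}\quad\text{on }\Sigma\setminus\bj(k),
\end{equation}
with the sign $+$ on $\overline{\Omega_k}$ and the sign $-$ elsewhere. Near a point of $\Sigma\setminus\bj(k)$, a large constant of the right sign satisfies \eqref{convex}. Near $\s\in\bj(k)$, take the linear function in $i)$. By Lemma \ref{eff} $i)$, the Hessian of $bw+2\ell^2$ at $\s$ is then that of $bw$ with its negative eigenvalue reversed, so \eqref{convex} holds near $\s$. Outside $\Sigma$, take $\ell=-1$. Since \eqref{convex} is a convex condition at each point, these local choices can be glued by a partition of unity, in which only one function is non-zero near each $\s\in\bj(k)$.
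\end{proof}

Set $\chi_k=G(\ell/\sqrt h)$ and $\widetilde Y_k=\chi_k(X)K$. Choose a smooth partition of unity $(\psi_\s)_{\s\in\bj(k)}$ on $\R^d$, independent of $h$, with $\psi_\s=1$ near $\s$. We apply Lemma \ref{flux} with $\xi_\s=\psi_\s\nabla\chi_k$, and we denote the resulting fluxes by $F_{k,\s}$. Our quasimodes are the Schwartz kernels
\begin{equation}\label{quasi}
Y_1=K,\qquad Y_k=\widetilde Y_k+\Gamma_k,\qquad\Gamma_k=\sum_{\s\in\bj(k)}\int_0^{t_\s}\cT_rF_{k,\s}\,dr\quad(k\ge2).
\end{equation}
The correction $\Gamma_k$ vanishes when $\kappa=0$. Its effect is to translate each flux in time:
\begin{equation}\label{AY}
\cA\widetilde Y_k=\sum_{\s\in\bj(k)}F_{k,\s},\qquad\cA Y_k=\sum_{\s\in\bj(k)}\cT_{t_\s}F_{k,\s}.
\end{equation}

\begin{proposition}\label{conv}
Let $k\ge2$. As $h\to0$, the following holds.

$i)$ For $\s\in\bj(k)$, $F^h_\s:=e^{b\sigma_k/2h}U_\s^*F_{k,\s}\to\epsilon_{k,\s}F^0$ in $\cS$, where $F^0$ is the model flux at $\s$.

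$ii)$ In $L^2(\R,g\,dt;\cH^d)$,
\[
e^{b\sigma_k/2h}(B_{j,t}Y_k)_j-\sum_{\s\in\bj(k)}\epsilon_{k,\s}\,(U_\s I_{\s,t})\,e_\s\longrightarrow0 .
\]

$iii)$ $\|Y_k-1_{\Omega_k}(X)K\|=\cO(h^{-d/4}e^{-b\sigma_k/2h})$.
\end{proposition}

\begin{proof}
In the rescaled variables at $\s$, let $\xi^h(X)=\sqrt h\,\xi_\s(\s+\sqrt hX)$ and $\ell_h(X)=h^{-1/2}\ell(\s+\sqrt hX)$. Then $F^h_\s=-i\xi^h\cdot\nabla_vK^h$, and
\[
R^h_{\s,j,\theta}:=h^{-1/2}e^{b\sigma_k/2h}U_\s^*R_{\s,j,\theta}=-i\xi^h\cdot\nabla_vM^h_{j,\theta}.
\]
We have $|\partial^\alpha\xi^h|\le C_\alpha(1+|X|)^{|\alpha|}e^{-\ell_h^2}$, and $\xi^h=\epsilon_{k,\s}\nabla\chi^0$ on any fixed ball for small $h$. The support of $\xi_\s$ lies in a fixed compact set which meets $\bj(k)$ only at $\s$. Lemma \ref{phase} $iii)$ therefore gives $\frac b2w_h+\ell_h^2\ge c|X|^2$ on the support of $\xi^h$. By Lemma \ref{heat} and $|v_h(X)|\le C|X|$, all the derivatives of $F^h_\s$ and $R^h_{\s,j,\theta}$ are $\cO(e^{-c(|X|^2+|v|^2)})$, uniformly in $h$ and $\theta$. These kernels converge locally, hence in $\cS$, to $\epsilon_{k,\s}F^0$ and $\epsilon_{k,\s}R^0_{j,\theta}$. This proves $i)$.

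By Lemma \ref{flux}, with the index $j$ referring in each term to the frame at $\s$,
\[
e^{b\sigma_k/2h}B_{j,0}\widetilde Y_k=\sum_\s U_\s\Phi^h(x_j,F_\s^h,R^h_{\s,j}).
\]
Lemma \ref{prop} and dominated convergence show that $\Phi^h(x_j,F_\s^h,R^h_{\s,j})$ tends to $\epsilon_{k,\s}\Phi^0(x_j,F^0,R_j^0)$, which is zero by Lemma \ref{model} $ii)$. Thus
\begin{equation}\label{small}
B_{j,0}\widetilde Y_k=o(e^{-b\sigma_k/2h}).
\end{equation}
Next, \eqref{quasi} and \eqref{AY} give $Y_k=\cT_t\widetilde Y_k+\sum_\s\int_t^{t_\s}\cT_rF_{k,\s}\,dr$. Using \eqref{cov}, we deduce
\[
e^{b\sigma_k/2h}B_{j,t}Y_k=e^{b\sigma_k/2h}\cT_tB_{j,0}\widetilde Y_k+\sum_\s U_\s\int_t^{t_\s}\cT^h_rB^h_{j,t-r}F^h_\s\,dr .
\]
The first term tends to $0$ uniformly in $t$, by \eqref{small}. By Lemma \ref{prop}, each integral is $\cO(e^{\omega_*|t|})$ uniformly in $h$. For fixed $t$, it converges to
\[
\epsilon_{k,\s}B^0_{j,t}\big(\Gamma^0(t_\s)-\Gamma^0(t)\big)=\epsilon_{k,\s}\delta_{j,1}I_{\s,t},
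\]
where we used Lemma \ref{model} $i)$. Now $ii)$ follows from \eqref{Weight} and dominated convergence.

Finally, $\Gamma_k=\cO(e^{-b\sigma_k/2h})$ by $i)$. On $\{w<\sigma_k\}$, Lemma \ref{phase} $ii)$ gives $|\chi_k-1_{\Omega_k}|\le e^{-\ell^2/h}$. By Lemma \ref{phase} $iii)$, we have on this set $|\chi_k-1_{\Omega_k}|^2e^{-bw/h}\le e^{-b\sigma_k/h}$. Elsewhere, $|\chi_k-1_{\Omega_k}|\le1$ and $w\ge\sigma_k$. Since $w$ grows quadratically, $iii)$ follows from \eqref{marg}.
\end{proof}

\section{Proof of the main results}\label{s5}

\subsection{Computation of interaction coefficients}

For $u=\sum\alpha_k\mathbf 1_k$, let $Y(u)=\sum\alpha_kY_k$. We denote by $\cY$ the space of these kernels.

\begin{proposition}\label{inter}
As $h\to0$, uniformly in $u$, in $Y,Y'\in\cY$ and in $Z\in\cB^1$,

$i)$ $\|Y(u)\|^2=(1+o(1))\,\cN(u)$ and $\cE(Y(u))=(1+o(1))\,\cD(u)$,

$ii)$ $\<\cA Y,Y'\>=o(1)\,\cE(Y)^{1/2}\cE(Y')^{1/2}$,

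$iii)$ $\fp(Y,Z)=o(1)\,\cE(Y)^{1/2}\|Z\|_\cE$,

$iv)$ $\fp(Z,Y)=\cO(1)\,\cE(Y)^{1/2}\|Z\|_\cE$.
\end{proposition}

\begin{proof}
By Lemma \ref{graded}, it suffices to estimate each matrix element with the corresponding exponential weight. Recall also that $Y_1$ is annihilated by $\cA$ and by the $B_{j,t}$.

Set $\Omega_1=\R^d$. Lemma \ref{heat}, \eqref{marg} and dominated convergence near each minimum give
\[
\|1_{\Omega_l}K\|^2=(1+o(1))\sum_{\m\in E_l}\cZ_\m\asymp e^{-bV(\m_l)/h}.
\]
The sets $\Omega_k$ are nested or disjoint like the $E_k$, and $\Omega_l\subset\Omega_k$ implies $V(\m_l)\ge V(\m_k)$. With Proposition \ref{conv} $iii)$ and $\sigma_k>V(\m_k)$, we obtain
\[
\<Y_k,Y_l\>=\cN(\mathbf 1_k,\mathbf 1_l)+o(e^{-b(V(\m_k)+V(\m_l))/2h}).
\]
For fixed $Z,Z'\in\cH$ and $\s\ne\s'$, we have $\<U_\s Z,U_{\s'}Z'\>\to0$. Hence Proposition \ref{conv} $ii)$, Lemma \ref{model} $iv)$ and \eqref{Dkl} give, for $k,l\ge2$,
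\[
\cE(Y_k,Y_l)=\cD(\mathbf 1_k,\mathbf 1_l)+o(e^{-b(\sigma_k+\sigma_l)/2h}).
\]
This proves $i)$.

The kernel $\widetilde Y_l$ is even in $v$ and $\cA\widetilde Y_k$ is odd, so they are orthogonal. As $\cA$ is antisymmetric, it follows that
\[
\<\cA Y_k,Y_l\>=\<\cA\widetilde Y_k,\Gamma_l\>-\<\Gamma_k,\cA Y_l\>.
\]
By \eqref{AY} and Proposition \ref{conv} $i)$, the product of the right-hand side with $e^{b(\sigma_k+\sigma_l)/2h}$ tends to
\[
\sum_{\s\in\bj(k)\cap\bj(l)}\epsilon_{k,\s}\epsilon_{l,\s}\int_0^{t_\s}\Big(\<F^0,\cT^0_rF^0\>-\<\cT^0_rF^0,\cT^0_{t_\s}F^0\>\Big)dr .
\]
Each integral vanishes, by unitarity and the change of variable $r\to t_\s-r$. This proves $ii)$.

By Proposition \ref{conv}, \eqref{AY} and the Cauchy--Schwarz inequality,
\[
e^{b\sigma_k/2h}\fp(Y_k,Z)=\sum_{\s\in\bj(k)}\epsilon_{k,\s}\Big\<\int g(t)(B^h_{1,t})^*I_{\s,t}\,dt-\kappa\cT^0_{t_\s}F^0,\ U_\s^*Z\Big\>+o(1)\|Z\|_\cE .
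\]
Lemma \ref{prop} shows that $(B^h_{1,t})^*I_{\s,t}$ is $\cO(e^{2\omega_*|t|})$ and converges to $(B^0_{1,t})^*I_{\s,t}$. By \eqref{Weight} and Lemma \ref{model} $iii)$, the left entry of each scalar product tends to $0$ in $\cH$. This proves $iii)$.

Finally, $|\fp(Z,Y_k)|\le\cE(Z)^{1/2}\cE(Y_k)^{1/2}+|\kappa|\,\|Z\|\,\|\cA Y_k\|$ and $\cA Y_k=\cO(e^{-b\sigma_k/2h})$, which gives $iv)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

By Proposition \ref{inter} $i)$, $\cY$ has dimension $n_0$. By the min-max principle, the eigenvalues $0=d_1<d_2\le\dots\le d_{n_0}$ of $\cE_{|\cY}$ satisfy
\begin{equation}\label{dk}
d_k=(1+o(1))\Lambda_k .
\end{equation}
They are exponentially small by Lemma \ref{graded}.

Let $\Pi$ be the spectral projector on $[0,\varepsilon_0)$ of the self-adjoint operator associated with $\cE$. Its rank is at most $n_0$ by Proposition \ref{rough}, and $\|(1-\Pi)Y\|=o(1)\|Y\|$ on $\cY$. Hence $\Pi\cY$ is the whole range of $\Pi$, and $\|\Pi Z\|=o(1)\|Z\|$ for $Z\perp\cY$. Setting $\varepsilon_*=\varepsilon_0/4$, we get
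\begin{equation}\label{gap}
\cE(Z)\ge2\varepsilon_*\|Z\|^2\qquad\text{for }Z\in\cB^1\cap\cY^\perp .
\end{equation}

We decompose the elements of $\cB^1$ as $Y+Z$, with $Y\in\cY$ and $Z\perp\cY$. For $\nu\in[0,1]$, consider
\[
\fp_\nu(Y+Z,Y'+Z')=\cE(Y,Y')+\fp(Z,Z')+\nu\big(-\kappa\<\cA Y,Y'\>+\fp(Y,Z')+\fp(Z,Y')\big).
\]
As $\cY$ is finite dimensional, the coefficient of $\nu$ has relative bound zero with respect to $\fp_0$. The associated operators $P_\nu$ thus form a holomorphic family of type (B) with compact resolvent \cite[Chapter VII]{Ka}, and $P_1=P$. By \eqref{gap}, the eigenvalues of $P_0$ in $\{\Re z\le\varepsilon_*\}$ are the $d_k$.

Let $P_\nu(Y+Z)=z(Y+Z)$, with $Y+Z\ne0$ and $\Re z\le\varepsilon_*$. Testing against $Z$ and taking real parts, we get
\[
\cE(Z)-\varepsilon_*\|Z\|^2\le|\fp(Y,Z)| .
\]
By \eqref{gap} and Proposition \ref{inter} $iii)$, it follows that $\|Z\|_\cE=o(1)\,\cE(Y)^{1/2}$. In particular, $Y\ne0$. We next test against $Y'\in\cY$ and use Proposition \ref{inter} $ii)$ and $iv)$. There is $\delta=\delta(h)\to0$, independent of $\nu$ and $z$, such that
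\[
|\cE(Y,Y')-z\<Y,Y'\>|\le\delta\,\cE(Y)^{1/2}\cE(Y')^{1/2}\qquad\text{for all }Y'\in\cY .
\]
Let $y_k$ be the coordinates of $Y$ in an orthonormal eigenbasis of $\cE_{|\cY}$. The last inequality means that
\[
zy_1=0\qquad\text{and}\qquad\sum_{k\ge2}\frac{|d_k-z|^2}{d_k}|y_k|^2\le\delta^2\sum_{k\ge2}d_k|y_k|^2 .
\]
Consequently, either $z=0$, or $|z-d_k|\le\delta d_k$ for some $k\ge2$.

For every $\nu$, the spectrum of $P_\nu$ in $\{\Re z\le\varepsilon_*\}$ therefore lies in the union of $\{0\}$ and of these discs. The total algebraic multiplicity in each connected component of this union does not depend on $\nu$. It is thus the number of $d_k$ in that component. Since a component containing $d_k$ has diameter $\cO(\delta d_k)$, the theorem follows from \eqref{dk}.\qed

\subsection{Proof of Corollary \ref{cor} and Theorem \ref{sharp}}

If $n_0=2$, then $\{\m_\s^+,\m_\s^-\}=\{\m_1,\m_2\}$ for every $\s\in\cV$, and $\Lambda_2$ is exactly the sum in Corollary \ref{cor} $i)$. Under the assumptions of $ii)$, the inclusion $E_l\subset E_k$ with $l\ne k$ forces $V(\m_l)>V(\m_k)$, and the leading matrix in \eqref{Dkl} is diagonal. Hence, uniformly in $u=\sum\alpha_k\mathbf 1_k$,
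\[
\cN(u)=(1+o(1))\sum_{k\ge1}|\alpha_k|^2\cZ_{\m_k},\qquad\cD(u)=(1+o(1))\sum_{k\ge2}|\alpha_k|^2\sum_{\s\in\bj(k)}\frac{\mu_\s}{2\pi}\cZ_\s .
\]
The min-max principle and Theorem \ref{main} give \eqref{EK}.

We turn to Theorem \ref{sharp}. Here $P$ is self-adjoint. For $R>0$, the weight $g_R=g1_{[-R,R]}$ satisfies \eqref{Weight}. It defines a smaller form with the same domain $\cB^1$, hence an operator with a smaller second eigenvalue. All the separating saddle points have level $\sigma_2$. Applying Corollary \ref{cor} $i)$ to $g_R$, we obtain
\[
\liminf_{h\to0}\ \lambda_2\,e^{b(\sigma_2-V(\m_2))/h}\ge c\,\eta_\s\int_{-R}^Rg(t)\big(\cosh(2\omega_\s t)-1\big)dt,
\]
with $c>0$ independent of $R$. We have $\eta_\s>0$ by \eqref{Cross}. When $b\omega_\s\ge\pi$, the integral tends to $+\infty$ with $R$, and the theorem is proved.\qed

\end{document}
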